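# The Kardar-Parisi-Zhang limit of time-crystalline chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Goldstone mode of broken time-translation symmetry converges to the solution of the Kardar-Parisi-Zhang (KPZ) equation in one dimension. The theorem covers every smooth, reflection-symmetric, nearest-neighbor oscillator chain with a linearly stable synchronous limit cycle and a nonzero phase nonlinearity. The noise tends to zero while the deterministic dynamics stays fixed. No internal symmetry, weak coupling or knowledge of the steady state is required, and the absence of vortices on KPZ scales is part of the conclusion. Applications include Van der Pol chains and driven-dissipative condensates.

*Introduction —* An extended system that oscillates spontaneously has a soft degree of freedom, the local phase of its oscillation. Daviet, Zelle, Asadollahi and Diehl [1] argued from symmetry that this mode, which they call the chronon, generically follows the KPZ equation [2]. They supported the claim by formal time averaging and by simulations of Van der Pol lattices.

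Their argument unifies work on phase reduction [3], noisy periodic states [4] and driven condensates [5]. Other recent studies find KPZ statistics numerically in oscillator rings [6] and extend the field theory to non-Abelian Goldstone modes [7].

These derivations do not control their errors. The chronon's coefficients oscillate rapidly with the fluctuating phase itself, and the gapped modes are as large as the phase gradients. On KPZ time scales, the naive size of several discarded terms diverges. Lattice instabilities and vortices can also invalidate the phase description [8].

Rigorous KPZ limits are known for particle systems [9], scalar growth equations [10] and models with explicit invariant measures [11]. The closest result is that of Adhikari and Chatterjee [12], for weakly noisy scalar recursions that commute with constant height shifts. A general oscillator chain has several components, no known invariant measure, and no shift symmetry at fixed time. For limit cycles, weak-noise phase diffusion has been proved at fixed system size [13], where KPZ behavior does not arise.

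Here we prove the one-dimensional prediction of Ref. [1] in the weak-noise limit, starting from the microscopic Langevin equation. To our knowledge, this is the first proof of a KPZ limit for general limit-cycle oscillators.

*Time-crystalline chains —* Consider $X_j\in\mathbb R^m$ on a ring of $N$ sites, with Itô dynamics
$$dX_j=F(X_{j-1},X_j,X_{j+1})\,dt+\varepsilon\,\Sigma(X_j)\,dB_j .\tag{1}$$
The $B_j$ are independent vector Brownian motions. The functions $F$ and $\Sigma$ are smooth, and $F$ is symmetric in its first and third arguments. The noise matrix $\Sigma$ may be degenerate.

Let $\gamma$ be a nonconstant solution of $\dot\gamma=F(\gamma,\gamma,\gamma)$ with minimal period $T$, and let $\langle\cdot\rangle$ denote the average over a period. Along $\gamma$, let $A(t)$ be the Jacobian of $X\mapsto F(X,X,X)$, and let $\Gamma(t)=\partial_1F$. A perturbation with wave number $k$ obeys
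$$\dot w=[A(t)-(2-2\cos k)\Gamma(t)]\,w,$$
with monodromy matrix $M(k)$. We assume linear stability.

**(H)** The eigenvalue $1$ of $M(0)$ is algebraically simple. All other eigenvalues of $M(k)$, $|k|\le\pi$, lie in the open unit disc. The constant $\nu$ below is positive.

Let $Q$ be the periodic solution of $\dot Q=-A^{\mathsf T}Q$ with $Q\cdot\dot\gamma=1$, and set
$$\nu=\langle Q\cdot\Gamma\dot\gamma\rangle,\qquad D=\langle|\Sigma(\gamma)^{\mathsf T}Q|^2\rangle,$$
$$g=\Big\langle Q(t)\cdot\partial_a^2F\big(\gamma(t-a),\gamma(t),\gamma(t+a)\big)\big|_{a=0}\Big\rangle .\tag{2}$$
These are the classical phase-reduction coefficients [3]. Our sign convention for $g$ is opposite to that of Ref. [1].

Near the cycle we write
$$X_j=\gamma(\theta_j)+E(\theta_j)\,r_j,\tag{3}$$
where the columns of $E(\theta)$ form a smooth periodic basis of $Q(\theta)^\perp$. The phases $\theta_j$ have units of time. They are lifted to $\mathbb R$, continuously in $t$.

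*Scaling limit of the Goldstone mode —* Fix $L,t_*>0$, put $\varepsilon^2=L/N$, and let $N\to\infty$. Take deterministic initial data with $\theta_{j+N}=\theta_j$ and
$$|r_j|\le C\varepsilon|\log\varepsilon|,\qquad|\theta_i-\theta_j|\le C\varepsilon|\log\varepsilon|\,|i-j|^{1/2}.\tag{4}$$
Assume that $\theta_{x/\varepsilon^2}(0)$, interpolated linearly, converges uniformly to a function $h_0(x)$. The synchronous state and almost every Brownian bridge profile qualify.

**Theorem.** *Assume (H) and $g\ne0$, and set $\lambda=g/2\nu$. There are constants $c_2,c_4$, depending only on the model, such that the following holds with $\omega_\varepsilon=1+c_2\varepsilon^2+c_4\varepsilon^4$.*

*(i) With probability tending to one, all $|r_j|$ and $|\theta_{j+1}-\theta_j|$ stay below $\varepsilon^{0.9999}$ up to time $t_*\varepsilon^{-4}$. In particular, no space-time vortex occurs.*

*(ii) The field*
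$$h^\varepsilon(t,x)=\theta_{x/\varepsilon^2}(t/\varepsilon^4)-\omega_\varepsilon t/\varepsilon^4$$
*converges in law in $C([0,t_*]\times\mathbb R/L\mathbb Z)$ to $h=\lambda^{-1}\log\mathcal Z$. Here $\mathcal Z$ solves the Itô equation*
$$\partial_t\mathcal Z=\nu\,\partial_x^2\mathcal Z+\lambda\sqrt D\,\mathcal Z\xi,\qquad\mathcal Z(0)=e^{\lambda h_0},\tag{5}$$
*with space-time white noise $\xi$. That is, $h$ is the Cole-Hopf solution of*
$$\partial_th=\nu\,\partial_x^2h+\tfrac g2(\partial_xh)^2+\sqrt D\,\xi .$$

The coefficients (2) are therefore exact in this limit. They include the feedback of the gapped modes, which Ref. [1] leaves as an unevaluated correction.

The proof is in the Supplemental Material (SM). It combines the microscopic Cole-Hopf strategy [9] with perturbed test functions [14]. Over times $\varepsilon^{-4}$, the drift of $e^{\lambda\theta_j}$ must be controlled through order $\varepsilon^4$. We cancel the orders $\varepsilon^2$ and $\varepsilon^3$ by adding polynomials in the phase gradients and gapped modes.

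The new step is the construction of these correctors, whose equations have small denominators at zero momentum. At second order the singularity disappears when $\lambda=g/2\nu$. At third order, reflection symmetry weakens it enough to leave a summable kernel. The fourth order is then averaged against a local Gaussian state.

*Scaling consequences —* By (i), the full oscillator field is $\gamma(\theta_j)+o(1)$. By (ii), the correlation function of its $n$th harmonic, with the rotation at rate $\omega_\varepsilon$ removed, converges to
$$\mathbb E\exp\big(2\pi in\,[h(t,x)-h(t',x')]/T\big).$$
This replaces the second-cumulant approximation of Ref. [1]. The theorem also yields the universal long-time statistics.

**Corollary.** *Suppose also that $D>0$ and $X_j(0)=\gamma(0)$. Put $x_0=8\nu^3/(g^2D)$ and $t_0=32\nu^5/(g^4D^2)$. As $\varepsilon\to0$, $L\to\infty$ and $\Lambda\to\infty$, in this order,*
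$$(2/\Lambda)^{1/3}\Big[\lambda h^\varepsilon\big(\Lambda t_0t,\;2^{1/3}\Lambda^{2/3}x_0x\big)+\Lambda t/24\Big]$$
*converges in law, locally uniformly on $t>0$, to the KPZ fixed point with flat initial data.*

*Proof.* The first limit is the Theorem. As $L\to\infty$, the solution of (5) converges to the solution on the line, by termwise convergence of its chaos expansion and the usual $L$-uniform moment bounds [15]. On the line, $\mathcal H(t,x)=\lambda h(t_0t,x_0x)$ solves $\partial_t\mathcal H=\frac12\partial_x^2\mathcal H+\frac12(\partial_x\mathcal H)^2+\xi$ with $\mathcal H(0)=0$. The displayed rescaling of this solution converges locally uniformly in law to the flat KPZ fixed point [17]. ∎

This gives the exponents $\beta=1/3$ and $z=3/2$, and the GOE Tracy-Widom one-point law.

*The Van der Pol chain —* After rescaling, the main example of Ref. [1] is
$$\ddot\phi_j-\alpha(1-\phi_j^2)\dot\phi_j+\phi_j-Z_1\Delta\dot\phi_j-Z_2\Delta\phi_j=\varepsilon\dot B_j,\tag{6}$$
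where $\Delta$ is the lattice Laplacian. Let $f$ be its limit cycle. Let $q$ be the periodic solution of $\ddot q+\alpha(1-f^2)\dot q+q=0$ with $\dot q\dot f+qf=-1$. Then (2) becomes
$$\nu=\langle q(Z_1\ddot f+Z_2\dot f)\rangle,\qquad g=2\langle q(Z_1\dddot f+Z_2\ddot f)\rangle,\qquad D=\langle q^2\rangle .\tag{7}$$
In the SM we verify (H) for all $Z_1,Z_2>0$ and all sufficiently small fixed $\alpha>0$. There $(\nu,g,D)=(Z_1/2,\,Z_2,\,1/8)+O(\alpha)$, so the theorem applies unconditionally. For larger $\alpha$, its hypotheses are conditions on a $2\times2$ Floquet problem.

*Driven-dissipative condensates —* Consider the lattice complex Ginzburg-Landau equation
$$d\psi_j=\big[(1+i\omega_0)\psi_j-(1+ib_2)|\psi_j|^2\psi_j+Z(1+ib_1)\Delta\psi_j\big]dt+\varepsilon(dB_j^1+i\,dB^2_j),$$
with $Z>0$. Its cycle is $e^{i\Omega t}$, where we take $\Omega=\omega_0-b_2\ne0$. Write $\varsigma=2-2\cos k$. In the rotating frame, the linearization has trace $-2-2Z\varsigma$ and determinant $2Z\varsigma(1+b_1b_2)+Z^2\varsigma^2(1+b_1^2)$. Since $Q\cdot(w\psi)=(\operatorname{Im}w-b_2\operatorname{Re}w)/\Omega$,
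$$\nu=Z(1+b_1b_2),\qquad g=2Z\Omega(b_2-b_1),\qquad D=(1+b_2^2)/\Omega^2 .$$
The KPZ description proposed in Ref. [5] thus holds at weak noise throughout the stable region $1+b_1b_2>0$, provided $b_1\ne b_2$.

Both (H) and $g\neq0$ persist under $C^3$-small reflection-symmetric changes of $F$. This follows from $\nu>0$ at small $k$, and from compactness at other $k$. The KPZ limit therefore survives any small fixed perturbation of this kind that breaks the $U(1)$ symmetry.

*Conclusion and outlook —* For reflection-symmetric chains, linear stability and $g\neq0$ suffice for a weak-noise KPZ limit. Both conditions concern only the noiseless dynamics.

The theorem does not address the predictions of Ref. [1] in dimensions $d\ge2$. Nor does it cover arbitrarily long times at fixed noise, where vortices are expected to end the KPZ regime. Traveling waves are a natural next case: without reflection symmetry, the cubic corrector is more singular.

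---

# Supplemental Material

Fix $\kappa=10^{-4}$, $\delta=\varepsilon^{1-\kappa}$, and a level $h_*>\sup|h_0|+1$. Constants may depend on the model, $L$, $t_*$, $h_*$ and the constant in (4), but never on $\varepsilon$. Times are microscopic and at most $t_*\varepsilon^{-4}$. Ring configurations are viewed as periodic configurations on $\mathbb Z$, and $\nabla f_j=f_{j+1}-f_j$.

## I. Linear theory

Put $y_j=(\theta_j,r_j)$ and $e=(1,0)$. In the coordinates (3), Itô's formula gives
$$dy_j=[b(y_{j-1},y_j,y_{j+1})+\varepsilon^2b^\circ(y_j)]\,dt+\varepsilon s(y_j)\,dB_j .\tag{S1}$$
The coefficients are smooth and $T$-periodic in each phase. On the cycle the gradient of $\theta$ is $Q$. Hence $b(te,te,te)=e$ and $\langle|s^\theta(te)|^2\rangle=D$.

We keep the names $A,\Gamma$ for the linearization $\dot w=Aw+\Gamma\Delta w$ in these coordinates. Uniform phase shifts are solutions, and $Q\cdot\delta X$ is conserved for uniform perturbations. Therefore $A=\operatorname{diag}(0,A_\perp)$ and $\langle\Gamma^{\theta\theta}\rangle=\nu$. First-order perturbation theory gives the critical multiplier
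$$\mu(k)=1-\nu Tk^2+O(k^4).\tag{S2}$$

The small variables are $u_j=(Sy)_j:=(\theta_{j+1}-\theta_j,\,r_j)$. Their linear dynamics $\dot u=\mathcal A(t)u$ is closed:
$$\dot u^\theta=\Gamma^{\theta\theta}\Delta u^\theta+\Gamma^{\theta r}\nabla\Delta r,\qquad\dot r_j=A_\perp r_j+\Gamma^{r\theta}(u^\theta_j-u^\theta_{j-1})+\Gamma^{rr}\Delta r_j .$$
Its monodromy matrix is conjugate to $M(k)$ for $k\ne0$ and equals $M(0)$ at $k=0$.

Let $G(t,t';x)$ be the Green function of the $w$ equation on $\mathbb Z$, and let $H=SG$. Note that $H$ annihilates the constant configuration $e$.

**Lemma 1.** *With $\bar t=1+t-t'$, we have $|\hat G(t,t';k)|\le Ce^{-ck^2\bar t}$. For every $n$,*
$$|G(t,t';x)|+\bar t^{1/2}|H(t,t';x)|\le C_n\bar t^{-1/2}\big(1+|x|/\bar t^{1/2}\big)^{-n}.$$

*Proof.* Up to factors that are bounded and smooth in $k$, $\hat G$ equals $M(k)^l$ with $l=\bar t/T+O(1)$. Near $k=0$ we have $M^l=\mu^l\Pi+(\text{remainder})$, where $\Pi(k)$ is the critical eigenprojection. By (H), the remainder and its $k$-derivatives decay exponentially in $l$. Away from $k=0$, the same holds for $M^l$ itself.

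Thus (S2) gives $|\partial_k^n\hat G|\le C_n\bar t^{n/2}e^{-ck^2\bar t}$. Because $\hat S(0)e=0$, the critical part of $\hat H$ has an extra factor of $k$, which gains $\bar t^{-1/2}$. Now integrate by parts in the inverse Fourier transform. ∎

For $\varphi\in\mathbb R$ and $\tau\le\infty$, define a Gaussian field using independent Brownian motions on all of $\mathbb Z$:
$$U_x^{\varphi,\tau}=\sum_{x'}\int_{\varphi-\tau}^{\varphi}H(\varphi,t';x-x')\,s(t'e)\,dB_{x'}(t').$$
Its law is $T$-periodic in $\varphi$ and invariant under translations. It is also invariant under the reflection $(u^\theta_x,r_x)\mapsto(-u^\theta_{-x-1},r_{-x})$ induced by $y_x\mapsto y_{-x}$.

By Lemma 1 and the bound $\int_{-\pi}^{\pi}|1-e^{ikd}|^2k^{-2}dk\le Cd$,
$$\mathbb E|U_x^{\varphi,\tau}|^2\le C,\qquad\mathbb E\Big|\sum_{0\le x<d}(U_x^{\varphi,\tau})^\theta\Big|^2\le Cd,\qquad\mathbb E|U_x^{\varphi,\infty}-U_x^{\varphi,\tau}|^2\le C\tau^{-1/2}.\tag{S3}$$
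The covariances of $U^{\varphi,\infty}$ are bounded and solve the Lyapunov equation of the finite-range operator $\mathcal A$. They are therefore Lipschitz in $\varphi$, uniformly in the sites.

## II. A microscopic Cole-Hopf transformation

### A. Power counting

Let $z_j=e^{\lambda\theta_j}$, and let $\mathcal L$ be the generator of (S1). For an observable $W$, write $W_j$ for its translate by $j$. The operators $\nabla$ and $\Delta$ act on this index.

In this section we restrict to configurations with
$$|r_j|\le\delta,\qquad|\theta_i-\theta_j|\le\delta|i-j|^{1/2}\tag{S4}$$
and $|\theta_i-\theta_j|\le2h_*$. The symbol $O(a)$ denotes an observable bounded there by $Caz_0$.

A *letter* is either a component of some $u_x$ or a normalized increment $v_x=|x|^{-1/2}(\theta_x-\theta_0)$. Every letter is bounded by $\delta$. A *monomial of order* $2a+d$ is
$$\varepsilon^{2a}z_0f(\theta_0)\times(\text{a product of $d$ letters at positions }x_1,\dots,x_d),$$
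with $f$ smooth, periodic and independent of $\varepsilon$. Its range is $R=1+\max_i|x_i|$. We use two classes of sums of monomials of order $n$:

- $\mathcal S_n$: only $u$-letters occur, and $\sum R^p\|f\|_{C^p}<\infty$ for all $p$.
- $\mathcal T_n\supset\mathcal S_n$: all letters may occur, and $\sum R^{1/4}\|f\|_{C^1}<\infty$.

For $W\in\mathcal T_n$, write $W=\varepsilon^nz_0W^\circ(\theta_0,u/\varepsilon)$. Its Gaussian mean
$$\langle\!\langle W\rangle\!\rangle=\frac1T\int_0^T\mathbb E\,W^\circ(\varphi,U^{\varphi,\infty})\,d\varphi$$
is finite by (S3).

We write $W\equiv W'$ if
$$W-W'=\nabla\big(J+O(\delta^3)\big)+W''+O(\delta^{9/2})\quad\text{for some }J\in\mathcal S_2,\ W''\in\mathcal T_4 .$$
The reflection $\rho$ preserves this relation. Indeed, $\rho\nabla J=-\nabla(\rho J)_{-1}$, and translating an element of $\mathcal S_2$ amounts to translating its letters, up to $O(\delta^3)$.

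Two rules suffice for all computations.

**Generator rule.** The drift of $u_x$ is a smooth function of $\theta_x$, nearby $u$'s and $\varepsilon^2$. It equals $(\mathcal A(\theta_x)u)_x$ plus terms of order at least two. Apply Itô's formula to a monomial in $u$-letters, and expand all coefficients about $\theta_0$. The part of $\mathcal L-\lambda$ that preserves the order is $\mathcal D+\mathcal C$, where:

- $\mathcal D$ is the derivation that sends $f$ to $f'$ and $u$ to $\mathcal A(\theta_0)u$, leaving $z_0$ fixed.
- $\mathcal C$ is the Itô contraction. It replaces two letters at distance at most one by $\varepsilon^2$ times a periodic function of $\theta_0$.

Writing $\theta_x-\theta_0$ as a sum of $u$'s costs only powers of $R$. For $W\in\mathcal S_n$, $n=2,3$, we therefore have
$$(\mathcal L-\lambda-\mathcal D-\mathcal C)W\in\mathcal S_{n+1}+\dots+\mathcal S_4+O(\delta^5).\tag{S5}$$

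We also need sums $P$ of cubic $u$-monomials indexed by $x_1=0$ and $(x_2,x_3)\in\mathbb Z^2$, with $\|f\|_{C^p}\le C_pR^{-3}$. For a smooth periodic coefficient $a$, we then use
$$\big|a(\theta_x)-a(\theta_0)-|x|^{1/2}a'(\theta_0)v_x\big|\le C|\theta_x-\theta_0|^{3/2}\le CR^{3/4}\delta^{3/2}.$$
Since $\sum_{\mathbb Z^2}R^{-3+3/4}<\infty$, the terms of order four lie in $\mathcal T_4$ and the remainder is $O(\delta^{9/2})$. Hence
$$(\mathcal L-\lambda)P\equiv\mathcal DP+\mathcal CP.\tag{S6}$$

On the ring, letters that are adjacent only modulo $N$ also contract. This requires $R\ge N/2-1$. These terms are smaller than any power of $\varepsilon$ in (S5), and are $O(\varepsilon^2\delta/N)=O(\delta^5)$ in (S6).

**Shift rule.** Let $\mathfrak m$ be a $u$-monomial with $x_1=x$. Its *normalization* $\mathfrak n$ is obtained by subtracting $x$ from all letter positions. Then
$$\mathfrak m-\mathfrak n=(\mathfrak n_x-\mathfrak n)+\varepsilon^{2a}\big[z_0f(\theta_0)-z_xf(\theta_x)\big]\prod_iu_{x_i}.$$
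The first term is, up to sign, the gradient of a sum of $|x|$ translates of $\mathfrak n$. Taylor expansion of the second term gives:

- For a sum in $\mathcal S_2$, the difference from its normalization is $\equiv$ an element of $\mathcal S_3$.
- A sum of order three is $\equiv$ its normalization, provided that $\sum(|x_1|+|x_1|^{1/2}R^{1/4})\|f\|_{C^2}<\infty$.

In the second case, each monomial contributes $\nabla O(|x|\delta^3)$, a monomial of order four containing $|x|^{1/2}v_x$, and a remainder $O(|x|\delta^5)$.

### B. The corrector equation

Write a sum of degree $d$ without factors of $\varepsilon$ as $z_0\sum_{\mathbf x}K(\theta_0;\mathbf x)[u_{x_1},\dots,u_{x_d}]$, where $K$ takes values in multilinear forms. Its *symbol* is
$$\hat K(\theta;p)=\sum_{\mathbf x}K(\theta;\mathbf x)e^{ip\cdot\mathbf x},\qquad p_1+\dots+p_d=0\pmod{2\pi}.$$
The Fourier coefficients of the symbol are the coefficients of the normalization. A sum with zero symbol therefore has zero normalization.

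**Lemma 2.**

*(a) Let $W\in\mathcal S_2$ be quadratic in $u$. Suppose that $W/z_0$ has zero period average on the uniform twist $u_x=e$. Then $\mathcal DP+W$ has zero symbol for some quadratic $P\in\mathcal S_2$.*

*(b) Let $W\in\mathcal S_3$ be cubic in $u$ and reflection invariant. Then $\mathcal DP+W$ has zero symbol for some cubic $P$ with $x_1=0$ and $\|f\|_{C^p}\le C_pR^{-3}$ for all $p$.*

*In both cases $W$ is represented by its permutation-symmetric kernel.*

*Proof.* Let $\Phi(\theta;p)$ be the tensor product of the fundamental matrices of $\dot u=\mathcal Au$ at wave numbers $p_1,\dots,p_d$. Put $\mathsf M(p)=\Phi(T;p)$. The equation to be solved is $\partial_\theta(\hat P\Phi)=-\hat W\Phi$. Its periodic solution is determined by
$$\hat P(0;p)=\Big(\int_0^T\hat W\Phi\,d\theta\Big)\big(1-\mathsf M(p)\big)^{-1}.$$
By (H), this is smooth for $p\ne0$.

Near $p=0$, the only eigenvalue of $\mathsf M$ close to one is the simple eigenvalue $\prod_i\mu(p_i)$. So $\hat P(\theta;p)$ is a smooth term plus a smooth multiple of
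$$\Xi(p)=\frac{\beta(p)}{1-\prod_i\mu(p_i)},\qquad\beta(p)=\int_0^T\hat W(\theta;p)\big[\psi_{p_1}(\theta),\dots,\psi_{p_d}(\theta)\big]\,d\theta .$$
Here $\psi_k$ is the critical Floquet solution with $\psi_k^\theta(0)=1$. The function $\beta$ is smooth and permutation symmetric. By (S2), the denominator is $\nu T|p|^2+O(|p|^4)$.

(a) The function $\beta(k,-k)$ is even. It vanishes at $k=0$ by hypothesis, because $\psi_0=e$. Hence $\Xi$ is smooth. The Fourier coefficients of $\hat P$ and of all its $\theta$-derivatives then decay rapidly.

(b) Reflection maps the solution $\psi_ke^{ikx}$ to $-e^{-ik}\psi_{-k}e^{-ikx}$. Since $\sum p_i=0$, invariance of $W$ gives $\beta(-p)=-\beta(p)$. A permutation-invariant linear function on the plane $\sum p_i=0$ vanishes, so $\beta=O(|p|^3)$. Consequently the $n$th derivatives of $\Xi$ are bounded by $C_n|p|^{1-n}$.

Split $\Xi$ smoothly into dyadic pieces supported on $|p|\sim2^{-l}$. After four integrations by parts, the $l$th piece contributes at most $C2^{-3l}(1+2^{-l}R)^{-4}$ to a Fourier coefficient of $\hat P$. The sum over $l$ is at most $CR^{-3}$. Derivatives in $\theta$ act only on the smooth factors. The equation extends to $p=0$ by continuity.

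In both cases, taking real parts gives a real solution. ∎

### C. Construction

**Proposition 3.** *There are constants $c_2,c_4$ and an observable $\zeta=z_0+P+\Delta\big(z_0\tilde k(\theta_0)\big)=z_0+O(\delta)$ such that*
$$(\mathcal L-\lambda\omega_\varepsilon)\zeta=\nu\Delta\zeta+\Delta O(\delta)+\nabla\big(J+O(\delta^3)\big)+W+O(\delta^{9/2}).\tag{S7}$$
*Here $J\in\mathcal S_2$, $W\in\mathcal T_4$ and $\langle\!\langle J\rangle\!\rangle=\langle\!\langle W\rangle\!\rangle=0$. The function $\tilde k$ is periodic, and $P$ is a sum of $u$-monomials of orders two and three with $\sum\|f\|_{C^2}<\infty$.*

*Proof. Order one.* The terms of order one in $(\mathcal L-\lambda)z_0$ are $\lambda z_0(\Gamma^{\theta\theta}\Delta\theta_0+\Gamma^{\theta r}\Delta r_0)$. Let $k_0$ be the periodic solution of $k_0'+\lambda k_0=\lambda\Gamma^{\theta\theta}$, which satisfies $\langle k_0\rangle=\nu$. Set
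$$V=z_0\big[k_0(\theta_0)+\lambda\Gamma^{\theta r}(\theta_0)r_0\big].$$
Then the Taylor expansion of $(\mathcal L-\lambda)z_0-\Delta V$ starts at order two.

*Order two.* Evaluate the quadratic part of this expansion on $\theta_x=\theta+ax$, $r=0$. The term $(\mathcal L-\lambda)z_0$ gives $\frac12\lambda a^2z_0$ times the expression whose average defines $g$ in (2). The term $\Delta V$ gives
$$a^2(e^{\lambda\theta}k_0)''=a^2z_0\big[\lambda^2\Gamma^{\theta\theta}+\lambda(\Gamma^{\theta\theta})'\big].$$
After division by $a^2z_0$, the difference has period average $\lambda g/2-\lambda^2\nu=0$. Lemma 2(a) therefore supplies a quadratic corrector $P^{(2)}$. By (S5) and the shift rule,
$$(\mathcal L-\lambda)(z_0+P^{(2)})-\Delta V\equiv\varepsilon^2z_0a_0(\theta_0)+(\text{an element of }\mathcal S_3)$$
for some periodic $a_0$.

Define $c_2=\langle a_0\rangle/\lambda$ and $\mathcal L'=\mathcal L-\lambda(1+c_2\varepsilon^2)$. Add the corrector $\varepsilon^2z_0f(\theta_0)$, where $f'=\langle a_0\rangle-a_0$. This gives $P_2\in\mathcal S_2$ and $W_3\in\mathcal S_3$ with
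$$\mathcal L'(z_0+P_2)-\Delta V\equiv W_3 .$$
Averaging this relation with its reflection makes $W_3$ reflection invariant.

*Order three.* Apply Lemma 2(b) to the cubic part of $W_3$, and call the result $P^{(3)}$. The monomials of $\mathcal DP^{(3)}$ have $|x_1|\le2$. By (S6) and the shift rule, adding $P^{(3)}$ removes the cubic terms.

What remains is $\varepsilon^2$ times a sum linear in $u$, coming from $W_3$ and $\mathcal CP^{(3)}$. A contraction requires two of the positions $0,x_2,x_3$ to be within distance one. Such triples lie on finitely many lines in $\mathbb Z^2$, along which $\sum R\cdot R^{-3}<\infty$. The shift rule thus reduces all linear terms to
$$\varepsilon^2z_0\big[a_1(\theta_0)u_0^\theta+a_2(\theta_0)\cdot r_0\big].$$

Let $\tilde a$ be the periodic solution of $\tilde a'+\lambda\tilde a=a_1$. The first term equals $\nabla(\varepsilon^2z_0\tilde a)$ up to terms of order at least four, so it is $\equiv0$.

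For the second term, add the corrector $\varepsilon^2z_0f(\theta_0)\cdot r_0$, where $f'+A_\perp^{\mathsf T}f=-a_2$. A periodic solution exists because the transverse multipliers differ from one. The additional terms of order three produced by $\mathcal D$ contain $u^\theta_0-u^\theta_{-1}$ or $\Delta r_0$, so they have zero normalization.

Writing $P$ for the sum of all correctors, we have shown that
$$\mathcal L'(z_0+P)=\Delta V+\nabla\big(J+O(\delta^3)\big)+W_4+O(\delta^{9/2}),\qquad J\in\mathcal S_2,\quad W_4\in\mathcal T_4 .$$

*Centering.* Average this identity with its reflection. Then $J$ becomes $(J-J')/2$, where $J'$ is $\rho J$ with its letters shifted by one site. The symmetries of $U^{\varphi,\infty}$ show that this current has zero Gaussian mean. Define $c_4=\langle\!\langle W_4\rangle\!\rangle/\lambda$ and $W=W_4-\lambda c_4\varepsilon^4z_0$.

Finally, choose a periodic $\tilde k$ with $\tilde k'=\nu-k_0$. Then
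$$V+(\mathcal L-\lambda\omega_\varepsilon)(z_0\tilde k)=\nu z_0+O(\delta)=\nu\zeta+O(\delta),$$
which proves (S7). All coefficients were defined on $\mathbb Z$, so $c_2$ and $c_4$ depend only on the model. ∎

## III. Averaging

From now on $O(a)$ has its ordinary meaning. We write $Y=O_*(a)$ if $\|Y\|_{L^p}\le C_pa$ for all $p<\infty$, uniformly in sites and deterministic times.

Let $\sigma$ be the first time at which equality holds in (S4), with $i\neq j$, or at which $\max_j|\theta_j-\omega_\varepsilon t|=h_*$. We cap $\sigma$ at $t_*\varepsilon^{-4}$. After $\sigma$, continue the process rigidly by $y_j(t)=y_j(\sigma)+(t-\sigma)e$. By (S1) and the Burkholder-Davis-Gundy (BDG) inequality, for $t'\le t$,
$$\theta_j(t)-\theta_j(t')-(t-t')=O_*\big(\delta(1+t-t')\big).\tag{S8}$$
Set $\bar z_j=e^{\lambda(\theta_j-\omega_\varepsilon t)}$, $\tau=\varepsilon^{-1/5}$ and $\eta=1/100$. Let $\mathcal F_t$ be the filtration, enlarged by the auxiliary Brownian motions used below.

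**Lemma 4.**

*(a) Fix $j$ and $t\ge\tau$, and put $\varphi(t)=\theta_j(t-\tau)+\tau$. There is an $\mathcal F_t$-measurable field $U(t)$ whose conditional law given $\mathcal F_{t-\tau}$ is that of $U^{\varphi(t),\tau}$, and such that*
$$\mathbf 1_{t\le\sigma}\big(u_{j+x}(t)-\varepsilon U_x(t)\big)=O_*(\delta\tau^{-1/4})\qquad\text{for }|x|\le\tau .$$

*(b) For all $t\geq0$ and $1\le d\le\varepsilon^{-2\kappa}$,*
$$\mathbf 1_{t\le\sigma}\big(|r_j|+d^{-1/2}|\theta_{j+d}-\theta_j|\big)=O_*(\varepsilon|\log\varepsilon|).\tag{S9}$$

*Proof.* Let $t_1=\max(t-\tau,0)$. For $t'\in[t_1,t]$, put
$$w_x(t')=y_{j+x}(t')-\big(\theta_j(t_1)+t'-t_1\big)e .$$
By (S4) and (S8), $w_x=O_*(\delta(\tau+|x|))$.

Until $\sigma$, the field $w$ solves the linearized equation with additive noise. The drift error is $O(\varepsilon^2+\sum_{|i|\le1}|w_{x+i}|^2)$, and the error in the noise coefficient is $O(\varepsilon|w_x|)$. The linear coefficients are $\mathcal F_{t_1}$-measurable, so Duhamel's formula applies.

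By Lemma 1 and the Minkowski and BDG inequalities, the two stopped errors contribute $O_*(\delta^2\tau^3)$ and $O_*(\varepsilon\delta\tau^2)$ at $|x|\le\tau$. On $\{t\le\sigma\}$ we obtain
$$u_{j+x}(t)=\big(H*w(t_1)\big)_x+\varepsilon U_x(t)+O_*(\delta^2\tau^3),\tag{S10}$$
where $U(t)$ is the stochastic convolution over $[t_1,t]$. In its definition we replace the periodic copies $B_{j+x'}$, $|x'|\ge N/2$, by independent Brownian motions. By Lemma 1, this changes $U_x$ by less than any power of $\varepsilon$.

Since $H$ annihilates $e$, the bounds (S4) give
$$|(H*w(t_1))_x|\le C\delta\sum_{x'}|H(x')|\,(1+|x'|)^{1/2}\le C\delta(1+t-t_1)^{-1/4}.$$
As $\delta\tau^3\le\tau^{-1/4}$, this proves (a).

For $t\ge\tau$, part (b) follows by summing (a) over $d$ sites and using (S3), because $d^{1/2}\delta\tau^{-1/4}\le\varepsilon$.

For $t<\tau$, use (S10) with the initial bounds (4). The initial term is $O(\varepsilon|\log\varepsilon|)$ by the estimate just given. Its phase component, summed over $d$ sites, is a component of $G*(w_{\cdot+d}(0)-w(0))$. This is $O(\varepsilon|\log\varepsilon|d^{1/2})$, since $G$ is bounded in $\ell^1$. The other two terms are estimated as before. ∎

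**Lemma 5.** *Let $W\in\mathcal T_n$, $n\le4$, satisfy $\langle\!\langle W\rangle\!\rangle=0$, and put $a_j(t)=\varepsilon^{-n}e^{-\lambda\omega_\varepsilon t}W_j(y(t))$. For every deterministic $C^1$ function $f_j(t)$ on the ring, defined for $t\in[0,t_2]$,*
$$\sup_{t\le t_2\wedge\sigma}\Big|\int_0^t\sum_jf_ja_j\Big|=O_*\Big(\varepsilon^\eta\!\int_0^{t_2}\!\|f\|_1+\varepsilon^{-1/2}\Big[\sup\|f\|_1+\int_0^{t_2}\!\|\dot f\|_1\Big]\Big).\tag{S11}$$

*Proof.* We first show that for any interval $I\subset[\tau,\infty)$ of length $\tau^2$,
$$\mathbf 1_{I\subset[0,\sigma]}\;\tau^{-2}\int_Ia_j\,dt=O_*(\varepsilon^\eta).\tag{S12}$$
Before $\sigma$, the factor $\bar z_j$ is bounded and $|a_j|\le C\varepsilon^{-4\kappa}$. We make three replacements.

1. Freeze $\bar z_j$ at the left end of $I$, and replace $\theta_j(t)$ by $\varphi(t)$ in the coefficients. By (S8), the error is $O_*(\varepsilon^{-4\kappa}\delta\tau^2)$.
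2. Drop all monomials of range greater than $\ell=\varepsilon^{-1/20}$. The error, and the change of the Gaussian mean, are $O(\varepsilon^{-4\kappa}\ell^{-1/4})$.
3. Replace $u_{j+x}(t)/\varepsilon$ by $U_x(t)$. By Lemma 4(a), the error is $O_*(\varepsilon^{-4\kappa}\ell^{1/2}\tau^{-1/4})$. The factor $\ell^{1/2}$ accounts for the $v$-letters.

Each error is $O_*(\varepsilon^\eta)$. Apart from the frozen factor, we are left with an $\mathcal F_t$-measurable variable $\widetilde W(t)=O_*(1)$. It is defined whether or not $t\le\sigma$, so we can drop the indicator.

Let $\bar W(\varphi)$ be the expectation of the truncated sum $W^\circ(\varphi,U^{\varphi,\infty})$. By (S3),
$$\mathbb E[\widetilde W(t)\mid\mathcal F_{t-\tau}]=\bar W(\varphi(t))+O(\ell^{1/2}\tau^{-1/4}).$$
By Wick's formula, $\bar W$ is periodic with Lipschitz constant at most $C\ell$. Its period average is $O(\varepsilon^\eta)$. By (S8), the average of $\bar W(\varphi(t))$ over $I$ is therefore $O_*(\varepsilon^\eta+\tau^{-2}+\ell\delta\tau^2)$.

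Along each progression $t,t+\tau,t+2\tau,\dots$, the variables $\widetilde W(t)-\mathbb E[\widetilde W(t)\mid\mathcal F_{t-\tau}]$ are martingale differences. Each progression has $O(\tau)$ points in $I$. By Burkholder's inequality, their average over $I$ is $O_*(\tau^{-1/2})$. This proves (S12).

To obtain (S11), divide $[\tau,t_2]$ into such intervals and freeze $f$ on each. Apply (S12) to the complete intervals. The freezing error and the two leftover end pieces are bounded using $\tau^2|a_j|\le C\varepsilon^{-1/2}$. ∎

## IV. Proof of the Theorem

**Step 1: an approximate heat equation.** For $t\le\sigma$, let $Y_j=e^{-\lambda\omega_\varepsilon t}\zeta_j$, so that $Y_j=\bar z_j+O(\delta)$. Proposition 3 gives
$$dY=\big[\nu\Delta Y+\Delta a^{(0)}+\varepsilon^2\nabla a^{(1)}+\varepsilon^4a^{(2)}\big]dt+d\mathcal M .\tag{S13}$$
Here $|a^{(0)}|\le C\delta$. The terms $a^{(1)}$ and $a^{(2)}$ satisfy (S11), because the remainders $\delta^3/\varepsilon^2$ and $\delta^{9/2}/\varepsilon^4$ are smaller than $\varepsilon^\eta$.

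After $\sigma$, set $a^{(i)}=0$ and continue (S13) with
$$d\mathcal M_j=\varepsilon\lambda\sqrt D\,\chi(Y_j)\,d\tilde B_j,\qquad\chi(Y)=\min\big(\max(Y,0),\,2e^{|\lambda|h_*}\big),$$
where the $\tilde B_j$ are new independent Brownian motions.

For deterministic $f$, the quadratic variation of $\sum_jf_j\mathcal M_j$ grows at a rate at most $C\varepsilon^2\|f\|_2^2$. Before $\sigma$, this rate is
$$\varepsilon^2\lambda^2\sum_jf_j^2\,\bar z_j^2\,|s^\theta(\theta_je)|^2+O\big(\varepsilon^2\|f\|_2\,(\delta\|f\|_2+\|\Delta f\|_2)\big).\tag{S14}$$
To see this, note that the coefficient of $dB_i$ coming from $P_j$ is at most $\varepsilon\delta$ times a summable function of $i-j$, and apply Young's inequality. The contribution of $\Delta(z\tilde k)$ is summed by parts.

**Step 2: regularity.** Let $p_t$ be the kernel of $e^{\nu t\Delta}$ on the ring. It satisfies $\|\nabla^np_t\|_1\le C_n(1+t)^{-n/2}$. Write the mild form of (S13) as
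$$Y=p_t*Y(0)+Y^{\rm noise}+Y^{\rm err}.$$
The BDG inequality and Parseval's identity give
$$Y^{\rm noise}_{j+d}(t)-Y^{\rm noise}_j(t')=O_*\big(\varepsilon d^{1/2}+\varepsilon|t-t'|^{1/4}\big).\tag{S15}$$

The contribution of $a^{(0)}$ to $Y^{\rm err}$ is at most $C\delta\int\|\Delta p\|_1\le C\delta|\log\varepsilon|$. For $a^{(1)}$ and $a^{(2)}$, we apply (S11) with $f$ built from $\varepsilon^2\nabla p$ and $\varepsilon^4p$. Up to time $t_*\varepsilon^{-4}$,
$$\int\big(\varepsilon^2\|\nabla p\|_1+\varepsilon^4\|p\|_1\big)\le C,\qquad\int\big(\varepsilon^2\|\nabla^2p\|_1+\varepsilon^4\|\nabla p\|_1\big)\le C\varepsilon^2|\log\varepsilon| .$$
For these kernels and for their spatial increments, the last term of (S11) is $O(\varepsilon^{3/2})$. Therefore
$$Y_j^{\rm err}=O_*(\varepsilon^\eta),\qquad Y^{\rm err}_{j+d}-Y_j^{\rm err}=O_*\big((\delta+\varepsilon^{2+\eta}d)\,|\log\varepsilon|\big).\tag{S16}$$
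By (4), the increments of $p_t*Y(0)$ are $O(\varepsilon|\log\varepsilon|d^{1/2}+\delta)$.

**Step 3: the bounds (S4) are not reached.** For $\varepsilon^{-2\kappa}\le d\le N$, both $\delta$ and $\varepsilon^2d$ are at most $C\varepsilon d^{1/2}$. Before $\sigma$, $\bar z$ is bounded away from zero. Step 2 therefore extends (S9) to all $1\le d\le N$.

The bound (S9) is smaller than the threshold in (S4) by the factor $\varepsilon^\kappa|\log\varepsilon|$. Apply Chebyshev's inequality with large $p$, and take a union bound over $j$, $d$ and a time grid of mesh $\varepsilon^{10}$. The oscillation of $y_j$ in one grid cell is $O_*(\varepsilon^6)$. With probability tending to one, (S4) thus holds on $[0,\sigma]$ with $\delta/2$ in place of $\delta$. On this event, $\sigma<t_*\varepsilon^{-4}$ is possible only if the level $h_*$ is reached.

The process $Y^{\rm err}$ is Lipschitz in time with constant $O(\varepsilon^{-4})$. The same grid argument and (S16) show that $\sup|Y^{\rm err}|\to0$ in probability.

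**Step 4: identification of the limit.** Let $Y^\varepsilon(t,x)=Y_{x/\varepsilon^2}(t/\varepsilon^4)$. Its heat-flow part converges uniformly. Its noise part is tight by (S15) and Kolmogorov's criterion. Hence $Y^\varepsilon$ is tight in the uniform topology.

Test (S13) against $f_j=\varepsilon^2f(\varepsilon^2j)$, with $f$ smooth on the circle. Then $\|\nabla^nf\|_1=O(\varepsilon^{2n})$. By (S11) and $|a^{(0)}|\le C\delta$, the three error terms vanish in the limit, uniformly in time.

The quadratic variations are uniformly bounded, and the error in (S14) integrates to $o(1)$. By (S8), on an interval of length $\tau$ before $\sigma$, the average of $\bar z_j^2(|s^\theta(\theta_je)|^2-D)$ is $O_*(\tau^{-1}+\delta\tau)$. Also $\bar z_j=\chi(Y_j)+O(\delta)$ before $\sigma$.

Consequently, for every limit point $\mathcal Y$, the process
$$(\mathcal Y_t,f)-(e^{\lambda h_0},f)-\nu\int_0^t(\mathcal Y_{t'},f'')\,dt'$$
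is a continuous martingale with quadratic variation $\lambda^2D\int_0^t(\chi(\mathcal Y_{t'})^2,f^2)\,dt'$.

A solution of this martingale problem solves $\partial_t\mathcal Y=\nu\partial_x^2\mathcal Y+\lambda\sqrt D\,\chi(\mathcal Y)\xi$ on an extension of the probability space. For Lipschitz $\chi$, that equation has a unique solution [15]. So $Y^\varepsilon$ converges in law to it.

**Step 5: removing the cutoff.** Let $\mathcal O$ be the open set of continuous functions with values strictly between $e^{-|\lambda|(h_*-1)}$ and $e^{|\lambda|(h_*-1)}$. When driven by the same noise, $\mathcal Y$ and $\mathcal Z$ coincide on $\{\mathcal Z\in\mathcal O\}$. Hence
$$\liminf_{\varepsilon\to0}\mathbb P(Y^\varepsilon\in\mathcal O)\ge\mathbb P(\mathcal Z\in\mathcal O).$$
The solution of (5) with continuous positive initial data is almost surely continuous and strictly positive [16]. The right side therefore tends to one as $h_*\to\infty$.

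For small $\varepsilon$, the level $h_*$ is not reached on $\{Y^\varepsilon\in\mathcal O\}$. On the intersection of this event with that of Step 3, we have $\sigma=t_*\varepsilon^{-4}$ and $e^{\lambda h^\varepsilon}=Y^\varepsilon+O(\delta)$. Letting $\varepsilon\to0$ and then $h_*\to\infty$ proves (i) and (ii). ∎

## V. Verification for the Van der Pol chain

Fix $Z_1,Z_2>0$ in (6), and let $\varsigma=2-2\cos k\in[0,4]$. For the uncoupled oscillator, first-order averaging changes the amplitude $a$ by $\pi\alpha a(1-a^2/4)$ in time $2\pi$. It leaves the angle unchanged, and the errors are $O(\alpha^2)$ in $C^1$. By the implicit function theorem, the cycle is smooth in $\alpha$, with $f=2\cos t+O(\alpha)$ and $T=2\pi+O(\alpha^2)$.

Averaging the coupling in the same way gives, in the variables $(\phi,\dot\phi)$,
$$M=1+2\pi\begin{pmatrix}-\alpha-\varsigma Z_1/2&\varsigma Z_2/2\\-\varsigma Z_2/2&-\varsigma Z_1/2\end{pmatrix}+O\big((\alpha+\varsigma)^2\big).$$
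The smooth function $\det(1-M)$ vanishes identically at $\varsigma=0$. Therefore
$$\det(1-M)=\pi^2\varsigma\Big[2Z_1\alpha+(Z_1^2+Z_2^2)\varsigma+O\big((\alpha+\varsigma)^2\big)\Big].$$
For small $\alpha,\varsigma>0$ we thus have $\det(1\pm M)>0$ and $0<\det M<1$. These inequalities place both multipliers in the open unit disc. At $\varsigma=0$, the multipliers are $1$ and $1-2\pi\alpha+O(\alpha^2)$.

For $\varsigma$ bounded away from zero, the linearized equation at $\alpha=0$ is the damped oscillator $\ddot w+\varsigma Z_1\dot w+(1+\varsigma Z_2)w=0$. Its stability persists for small $\alpha$ by compactness.

Finally, $Q(0)$ is the left null vector of $(M-1)/\alpha=\operatorname{diag}(-2\pi,0)+O(\alpha)$ at $\varsigma=0$. Normalizing it against $\dot\gamma(0)=(0,-2)+O(\alpha)$ gives $q=-\frac12\cos t+O(\alpha)$ for the second component of $Q$. Substitution in (7) yields $(\nu,g,D)=(Z_1/2,\,Z_2,\,1/8)+O(\alpha)$. Hence (H) holds and $g\neq0$ for small $\alpha>0$. ∎
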